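\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{defin}{\medskip\noindent\textbf{Definition.}}{\medskip}
\newcommand{\sph}{S^{n-1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}
\begin{document}
\title{Almost All Nonnegative Forms Need Denominators of Linear Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine how much of the cone of nonnegative forms is covered by solutions of Hilbert's 17th problem of a given degree. Fix $k\ge2$. Among nonnegative forms of degree $2k$ in $n$ variables, consider those that become sums of squares after multiplication by some nonzero sum of squares of degree $2m\le 2n$. We show that their volume ratio is $(m/n)^{(k-1)/2}$, up to powers of $\log(en/m)$. Consequently all but an exponentially small proportion of nonnegative forms require denominators of degree linear in $n$. The upper bound persists when the sums of squares in the numerator are replaced by an arbitrary semidefinite certificate of comparable size. Thus the multiplier $(x_1^2+\ldots+x_n^2)^m$ is nearly optimal for volume, both among all denominators and among all semidefinite programs.
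\end{abstract}

\section{Introduction and Results}
\subsection{Introduction}
Write $P_{n,d}$ for the space of real forms of degree $d$ in $n\ge2$ variables, and $D_d$ for its dimension. Inside $P_{n,2d}$ lie the cone $C_{n,2d}$ of nonnegative forms and the cone $Sq_{n,2d}$ of sums of squares. Throughout, $k\ge2$ is fixed, and
\[
P=P_{n,2k},\qquad C=C_{n,2k},\qquad D=D_{2k},\qquad r^2=x_1^2+\ldots+x_n^2 .
\]
The notations $\lesssim$, $O(\cdot)$ and the constants $c,c_1,c_2,\ldots$ depend on $k$ only.

By Artin's solution of Hilbert's 17th problem, $C$ is the increasing union of the sets
\[
\cA(m)=\bigl\{f\in P \mid qf\in Sq_{n,2m+2k}\ \text{ for some nonzero } q\in Sq_{n,2m}\bigr\}.
\]
In particular, $\cA(m)$ contains every form $\sum (p_i/p)^2\in P$ with $\deg p\le m$. The multiplier $q$ may depend on $f$, so there is no reason for $\cA(m)$ to be convex. Fixing the multiplier gives the convex subcone
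\[
\cU(m)=\bigl\{f\in P\mid r^{2m}f\in Sq_{n,2m+2k}\bigr\}.
\]

We measure these sets as Blekherman does in \cite{B1}. Let $\sigma$ be the uniform probability measure on $\sph$. For a cone $S\subseteq C$, let $\overline S$ consist of the $f\in S$ with $\int f\,d\sigma=1$, and put
\[
\varrho(S)=\left(\frac{\vol \overline S}{\vol\overline C}\right)^{1/(D-1)} .
\]
It is shown in \cite{B1} that the forms $f$ for which $r^{2m}f$ is a sum of even powers of linear forms have $\varrho$ close to $1$ once $m/n$ is large. At the other end, $\varrho(Sq_{n,2k})$ has order $n^{-(k-1)/2}$ \cite{B2}. These results leave open whether a well chosen denominator of small degree, or a better certificate than a sum of squares, already captures a large part of $C$. We show that neither does.

\begin{defin}
A cone is a \emph{spectrahedral shadow of size $R$} if it is a linear image of the intersection of the cone of positive semidefinite $R\times R$ matrices with a linear subspace. For such a cone $K\subseteq C_{n,2m+2k}$, let
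\[
\cA(m,K)=\bigl\{f\in P\mid qf\in K\ \text{ for some nonzero } q\in Sq_{n,2m}\bigr\}.
\]
\end{defin}

These sets are semialgebraic, hence measurable. We recover $\cA(m)$ from $K=Sq_{n,2m+2k}$, which has size $D_{m+k}$. Also $\cA(0,K)=K$.

\subsection{Volume Results}
Our results are the following.
\begin{enumerate}
\item For $1\le m\le n$,
\[
\frac{(m/n)^{(k-1)/2}}{\sqrt{\log(en/m)}}\ \lesssim\ \varrho(\cU(m))\ \le\ \varrho(\cA(m))\ \lesssim\ \Bigl(\frac mn\Bigr)^{(k-1)/2}\log^{k^2}\frac{en}{m}.
\]
(cf.\ Theorem \ref{artin})
\item For some $c>0$ and all $1\le m\le cn$, a uniformly random form in $\overline C$ lies in $\cA(m)$ with probability at most $2^{-(D-1)}$. (cf.\ Corollary \ref{almostall})
\item Let $K\subseteq C_{n,2m+2k}$ be any spectrahedral shadow of size $R$, and suppose that $\ell=\log(nR)+m\log(en/m)$ is at most $n$. Then
\[
\varrho(\cA(m,K))\lesssim\Bigl(\frac \ell n\Bigr)^{(k-1)/2}\log^{\gamma}\frac{en}{\ell},\qquad \gamma=\frac{k^2+4k-3}4 .
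\]
(cf.\ Theorem \ref{main})
\item For $n^{k+1}\le R\le e^n$, the best volume ratio of a spectrahedral shadow of size at most $R$ inside $C$ is $(\log R/n)^{(k-1)/2}$, up to powers of $\log(en/\log R)$. A constant ratio requires size $e^{\Omega(n)}$. (cf.\ Corollary \ref{shadows})
\end{enumerate}
The logarithms involve only $n/m$ or $n/\ell$, so the threshold for a constant volume ratio is exactly of order $n$. We do not determine the best powers of these logarithms, and we do not treat growing $k$.

\subsection{Earlier Work}
Blekherman, Gouveia and Pfeiffer \cite{BGP} constructed a special quartic, based on the hypercube, whose denominators have degree linear in $n$. Result (2) shows that this behavior is typical. We know of no earlier volume estimate for arbitrary denominators. For a general upper bound on the degree see Lombardi, Perrucci and Roy \cite{LPR}. For the multiplier $r^{2m}$ see Reznick \cite{Rez} and Fang and Fawzi \cite{FF}.

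The lower bound in (1) comes from a known type of certificate for random tensors \cite{BGL,Has}. The new part of (1) is the upper bound. Limitations of the usual sum of squares hierarchy on random tensors were proved in \cite{HKP,PR} for levels up to a small power of $n$. Those results concern a fixed multiplier and a typical direction, while volume can be carried by exponentially rare directions.

Scheiderer \cite{Sch} proved that $C$ is in general not a spectrahedral shadow. Lower bounds on the size of semidefinite relaxations were obtained by Lee, Raghavendra and Steurer \cite{LRS}, and were carried over to separable states in \cite{GHR}. Exponential bounds appeared recently for the matching polytope \cite{OAI} and, in work of Kothari and Lin \cite{KL}, for constraint satisfaction problems. Like \cite{LRS}, we replace an arbitrary positive semidefinite matrix function by a square of low degree. The statement we need is Theorem \ref{cube}. We prove it in full, but we have not compared it with the proofs in \cite{KL,OAI} and claim no priority for it. The signed density in Section 5 is an instance of the pseudo-calibration method of \cite{BHK}.

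Section 2 collects standard facts, and Section 3 treats the multiplier $r^{2m}$. Section 4 contains the approximation theorem on the cube. In Section 5 we use it to bound the mean width of a family of nonnegative functions with a small semidefinite factorization. Section 6 shows that, on a suitable neighborhood of any form, the unknown denominators can be removed at the cost of a small additive error. In Section 7 we apply this at every scale and obtain the volume bounds.

\section{Preliminaries}
\subsection{Gaussian Forms}
We give $P$ the inner product of $L^2(\sigma)$. Let $Z(x,y)$ be its reproducing kernel, and let $G$ be a standard Gaussian vector in $P$. We shall use the inequality
\begin{equation}\label{sup}
\|f\|_\infty\le D_k\int f\,d\sigma\qquad (f\in C)
\end{equation}
of \cite[Theorem 6.3]{B1}. We shall also use $\log D_j\le j\log(e(n+j)/j)$.

Put
\[
\mu_s=\int x_n^{2s}\,d\sigma=\frac{1\cdot3\cdots(2s-1)}{n(n+2)\cdots(n+2s-2)}\le\Bigl(\frac{2s}n\Bigr)^s .
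\]
By \cite[Lemma 7.4]{B1}, the integral operator with kernel $\ip xy^{2s}$ acts on spherical harmonics of degree $2i\le 2s$ as the scalar
\[
\lambda_i(s)=\mu_s\prod_{j<i}\frac{s-j}{s+j+n/2}.
\]

The \emph{Kostlan form} is $g=\sum_{I\in[n]^{2k}}\xi_Ix_I$, where the $\xi_I$ are independent standard Gaussians and $x_I=x_{i_1}\cdots x_{i_{2k}}$. It satisfies $\E g(x)g(y)=\ip xy^{2k}$. Its covariance operator on $P$ therefore has trace $1$ and smallest eigenvalue $\lambda_k(k)\gtrsim1/D$. So $g$ is distributed as $\sqrt{\lambda_k(k)}\,G$ plus an independent centered Gaussian. By Jensen's inequality,
\begin{equation}\label{compare}
\E\Psi(G)\lesssim\sqrt D\;\E\Psi(g)
\end{equation}
for every convex, positively homogeneous function $\Psi$ on $P$.

\begin{lemma}\label{kernel}
Let $n\ge2k^2+k+1$ and $\vartheta(s)=\binom sk\mu_s/\mu_k$. For $s\ge s'\ge k$,
\[
\iint Z(x,y)\ip xy^{2s}\,d\sigma(x)\,d\sigma(y)\le\vartheta(s').
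\]
\end{lemma}
\begin{proof}
The integral is the sum of the eigenvalues $\lambda_i(s)$ on $P$, counted with multiplicity. For $s=k$ it equals $1$. The product formula gives $\lambda_i(s)\le\vartheta(s)\lambda_i(k)$ for $i\le k$, so the integral is at most $\vartheta(s)$. Finally,
\[
\frac{\vartheta(s+1)}{\vartheta(s)}=\frac{(2s+1)(s+1)}{(2s+n)(s+1-k)}\le1,
\]
because $(n-1)(s+1)\ge k(2s+n)$ for $s\ge k$.
\end{proof}

\subsection{Semidefinite Factorizations}
\begin{defin}
A family of functions $F_h(x)$, indexed by $h$, has \emph{rank at most $R$} if
\[
F_h(x)=\tr\bigl(A(h)B(x)\bigr)
\]
with positive semidefinite $R\times R$ matrices $A(h)$ and $B(x)$, where $B$ is bounded and Borel measurable.
\end{defin}

Direct sums and Kronecker products show that rank is subadditive and submultiplicative. It does not increase if we multiply by a bounded nonnegative Borel function of $x$, or average over some of the variables in $x$. Sums of squares of elements of a fixed $R$-dimensional space of bounded Borel functions have rank at most $R$. A family of forms of a fixed even degree that has rank at most $R$ on $\sph$ has rank at most $R$ on every bounded subset of $\R^n$, by homogeneity.

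Part (a) below is from \cite{GPT}. Part (b) is a version of the rescaling in \cite{BDP}.

\begin{lemma}\label{rank}
\begin{enumerate}
\item[(a)] A spectrahedral shadow $K\subseteq C_{n,2d}$ of size $R$, viewed as a family of functions on $\sph$, has rank at most $R$.
\item[(b)] If $F_h\le\Delta$ has rank at most $R$, then it has a factorization of size at most $R$ with $\tr A(h)\le1$ and $\tr B(x)\le R\Delta$.
\item[(c)] Under the same assumptions, $R\Delta-F_h$ has rank at most $R+2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $K$ be the image under $\pi$ of the positive semidefinite matrices in a subspace $L$. After passing to a face, we may assume that $L$ contains a positive definite matrix $A_0$. By conic duality the functional $A\mapsto\pi(A)(x)$ on $L$ equals $\tr(AB(x))$ for some $B(x)\succeq0$. The choice of least Frobenius norm is semialgebraic in $x$. It is bounded because $\tr(A_0B(x))=\pi(A_0)(x)$.

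(b) Restrict all matrices to the span of the ranges of the $B(x)$. Choose $B_0$ of maximal determinant in the closed convex hull of the $B(x)$, and change coordinates so that $B_0=I$. Maximality gives $\tr B(x)\le R$. Also $\tr A(h)=\tr(A(h)B_0)\le\Delta$. Now rescale.

(c) With the factorization in (b),
\[
R\Delta-F_h=(R\Delta-\tr B)+(1-\tr A)\tr B+\tr\bigl(A((\tr B)I-B)\bigr).\qedhere
\]
\end{proof}

\subsection{Covering Numbers}
The \emph{width} of a bounded set $W\subset P$ is $\omega(W)=\E\sup_{h\in W}\ip Gh$. We use Sudakov's inequality and its dual \cite[Section 3.3]{LT}:
\begin{itemize}
\item $W$ can be covered by $\exp O(\omega(W)^2/t^2)$ Euclidean balls of radius $t$.
\item For any norm $\|\cdot\|_*$, a Euclidean ball of radius $t$ can be covered by $\exp O\bigl((t\,\E\|G\|_*/s)^2\bigr)$ balls of radius $s$ in that norm.
\end{itemize}

\section{The Uniform Denominator}
\begin{defin}
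For $\nu\ge k$, let $\|h\|_{(\nu)}$ be the least $\theta$ such that both forms $\theta r^{2k}\pm h$ lie in $\cU(\nu-k)$. For $\nu\le 2n$ put
\[
\theta_\nu=(n/\nu)^{k/2}\sqrt{\nu\log(en/\nu)} .
\]
\end{defin}

This defines a norm on $P$, and $\|h\|_\infty\le\|h\|_{(\nu)}$. If all $h$ in some set satisfy $\|h\|_{(\nu)}\le\theta$, then each of the two families $\theta r^{2k}\pm h$ has rank at most $D_\nu$. The next estimate is a variant of those in \cite{BGL,Has}.

\begin{lemma}\label{random}
For $k\le\nu\le2n$ we have $\E\|g\|_{(\nu)}\lesssim\theta_\nu$. In particular, $\E\|g\|_\infty\lesssim\sqrt n$.
\end{lemma}
\begin{proof}
Give the polynomial ring the Fischer inner product, in which $\partial_i$ is adjoint to multiplication by $x_i$. Let $\nu^{\underline k}=\nu(\nu-1)\cdots(\nu-k+1)$. For $I,J\in[n]^k$ consider the operators $A_{IJ}=x_I\partial_J/\nu^{\underline k}$ on $P_{n,\nu}$, and put $T=\sum\xi_{IJ}A_{IJ}$.

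For $y\in\sph$, the form $e_y=\ip y\cdot^\nu/\sqrt{\nu!}$ is a unit vector with $\ip{e_y}{A_{IJ}e_y}=y_Iy_J$. Hence $g(y)=\ip{e_y}{Te_y}$, and so $\|g\|_{(\nu)}\le\|T\|$.

On forms of degree $j$ we have $\sum x_i\partial_i=j$ and $\sum\partial_ix_i=n+j$. Therefore
\[
\sum A_{IJ}A_{IJ}^T=\sum A_{IJ}^TA_{IJ}\preceq v I,\qquad v=\frac{(n+\nu)^k}{\nu^{\underline k}}\lesssim\Bigl(\frac n\nu\Bigr)^k .
\]
The inequality for matrix Gaussian series \cite[Theorem 4.1.1]{Tr} gives $\E\|T\|\le\sqrt{2v\log(2D_\nu)}\lesssim\theta_\nu$. For the last assertion take $\nu=\max(n,k)$ when $n\ge k$; the finitely many smaller $n$ only affect the constant.
\end{proof}

\begin{prop}\label{lower}
For $1\le m\le n$ we have $\varrho(\cU(m))\gtrsim(m/n)^{(k-1)/2}/\sqrt{\log(en/m)}$.
\end{prop}
\begin{proof}
We may assume $n\ge k$. Put $\nu=m+k$. The base of $\cU(m)$ contains $r^{2k}+h$ for all $h$ of integral zero with $\|h\|_{(\nu)}\le1$. By Lemma \ref{random} and \eqref{compare}, the average of $\|\cdot\|_{(\nu)}$ over the unit sphere of the hyperplane $\int h\,d\sigma=0$ is $O(\theta_\nu)$. Integration in polar coordinates and Jensen's inequality show that the base has volume radius at least $c/\theta_\nu$. (The volume radius is the radius of a Euclidean ball of equal volume.) The volume radius of $\overline C$ is $O(n^{-1/2})$ by \cite{B2}.
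\end{proof}

\section{Matrix Functions on the Cube}
For $\varepsilon\in\{\pm1\}^N$ and $U\subseteq[N]$, write $\varepsilon_U=\prod_{i\in U}\varepsilon_i$. The noise operator $T_\rho$ multiplies the Fourier coefficient $\widehat F(U)$ by $\rho^{|U|}$. In this section $L^2$ and $L^4$ norms of matrix functions refer to the Frobenius norm and the uniform measure.

We begin with a single coordinate.

\begin{lemma}\label{twopoint}
Let $1<p\le2$, $z\ge1$ and $z\rho^2\le1-1/p$. Let $X_+,X_-\succeq0$. Then there is a $2\times2$ block matrix $\Gamma\succeq0$ such that
\[
\Gamma_{00}+\Gamma_{11}=\frac{X_++X_-}2,\qquad \Gamma_{01}+\Gamma_{10}=\rho\,\frac{X_+-X_-}2,
\]
and such that $Y=\diag(I,\sqrt zI)\,\Gamma\,\diag(I,\sqrt zI)$ satisfies
\[
\tr Y^p\le\tfrac12(\tr X_+^p+\tr X_-^p).
\]
\end{lemma}
\begin{proof}
Write $\sqrt{X_\pm}=a_0\pm a_1$, and let $X=(X_++X_-)/2=a_0^2+a_1^2$. Put $t=\rho\sqrt z$ and
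\[
V=\begin{pmatrix}a_0&\sqrt{1-\rho^2}\,a_1\\ \rho a_1&0\end{pmatrix},\qquad
M=\begin{pmatrix}a_0&a_1\\ ta_1&0\end{pmatrix}.
\]
The matrix $\Gamma=VV^T$ satisfies the two linear conditions, and $Y\preceq MM^T$. Hence $\tr Y^p\le\tr(M^TM)^p=\psi(t^2)$, where
\[
\psi(v)=\tr\bigl((a_0\ a_1)^T(a_0\ a_1)+v\diag(a_1^2,0)\bigr)^p .
\]
Note that $\psi(0)=\tr X^p$. The function $x^{p-1}$ is operator concave and operator monotone \cite[Chapter V]{Bh}. By concavity, a diagonal block of the $(p-1)$-th power of a positive semidefinite matrix is at most the $(p-1)$-th power of that block. So for $0\le v\le1$,
\[
\psi'(v)\le p\tr\bigl(a_1^2(a_0^2+va_1^2)^{p-1}\bigr)\le p\tr(a_1^2X^{p-1}).
\]
Since $pt^2\le p-1$, we obtain
\begin{equation}\label{cost}
\tr Y^p\le\tr X^p+(p-1)\tr(a_1^2X^{p-1}).
\end{equation}

Next, for real $x,a\ge0$,
\[
x^p-a^p-pa^{p-1}(x-a)\ge(p-1)a^{p-1}(\sqrt x-\sqrt a)^2 .
\]
Indeed, for $a=1$ and $x=y^2$ this reduces to $y^{2p-1}\ge1+(2p-1)(y-1)$. Apply it to each eigenvalue $x$ of $X_\pm$ and each eigenvalue $a$ of $X$. Weight by the squared inner product of the corresponding unit eigenvectors, and sum. The result is
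\[
\tr X_\pm^p-\tr X^p-p\tr X^{p-1}(X_\pm-X)\ge(p-1)\tr\bigl((\sqrt{X_\pm}-\sqrt X)^2X^{p-1}\bigr).
\]
Now average over the two signs. The linear terms cancel, and the average of $(\sqrt{X_\pm}-\sqrt X)^2$ is $a_1^2+(a_0-\sqrt X)^2\succeq a_1^2$. So the right side of \eqref{cost} is at most $\frac12(\tr X_+^p+\tr X_-^p)$.
\end{proof}

\begin{theorem}\label{cube}
Let $\tau\ge1$ be an integer, let $N\ge e\tau$, and put $\rho=(33\log(eN/\tau))^{-1/2}$. Let $F$ be a function on $\{\pm1\}^N$ whose values are positive semidefinite $R\times R$ matrices of trace at most $1$. Then there is a matrix polynomial $\Phi$ of degree at most $\tau$ with
\[
\|T_\rho F-\Phi\Phi^T\|_2\le3R\,2^{-\tau}.
\]
\end{theorem}
\begin{proof}
Let $z=33$ and $1-1/p=1/\log(eN/\tau)$. We apply Lemma \ref{twopoint} to the coordinates in turn. At each step it is applied, for every value of the later coordinates, to the pair of weighted matrices $Y$ produced by the previous step. The conditions on $\Gamma$ are linear, so they are preserved when the earlier weights are removed. After $N$ steps we have a block matrix $(\Gamma_{UV})_{U,V\subseteq[N]}\succeq0$ such that
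\[
T_\rho F(\varepsilon)=\sum_{U,V}\varepsilon_U\varepsilon_V\Gamma_{UV},\qquad \tr Y^p\le\E\tr F^p\le1,
\]
where $Y_{UV}=z^{(|U|+|V|)/2}\Gamma_{UV}$.

Factor $\Gamma_{UV}=\Omega_U\Omega_V^T$, and put $\Omega(\varepsilon)=\sum\varepsilon_U\Omega_U$. Then $T_\rho F=\Omega\Omega^T$, and so $\|\Omega\|_4\le1$. Let $\Omega^{(j)}$ be the part of $\Omega$ of degree $j$. For $j>\tau$, H\"older's inequality gives
\[
\|\Omega^{(j)}\|_2^2=z^{-j}\sum_{|U|=j}\tr Y_{UU}\le z^{-j}\left(R\binom Nj\right)^{1-1/p}\le R\,(e/z)^j ,
\]
since $\binom Nj\le(eN/\tau)^j$. Bonami's inequality \cite[Chapter 9]{OD}, applied to each entry and combined with Minkowski's inequality, yields
\[
\|\Omega^{(j)}\|_4\le3^{j/2}\|\Omega^{(j)}\|_2\le\sqrt R\,2^{-j}.
\]
Hence $\Omega'=\sum_{j>\tau}\Omega^{(j)}$ satisfies $\|\Omega'\|_4\le\sqrt R\,2^{-\tau}$. For $\Phi=\Omega-\Omega'$ the error is at most $2\|\Omega\|_4\|\Omega'\|_4+\|\Omega'\|_4^2\le3R2^{-\tau}$.
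\end{proof}

\section{Mean Width of a Family of Small Rank}
For $1\le\tau\le n$ put
\[
\delta_\tau=(n/\tau)^{k/2}\sqrt{\tau/\log(en/\tau)} .
\]

\begin{theorem}\label{width}
There is $c>0$ with the following property. Let $W\subset P$ be a nonempty set with $\|h\|_2\le s$ for $h\in W$. Let $w$ be a bounded Borel function on $\sph$ with $\int w\,d\sigma\le w_0$, where $w_0\ge1$. Suppose that the family $w+h$, $h\in W$, has rank at most $R$ and values at most $\Delta$, where $\Delta\ge1$. If $\tau$ is an integer with $\log_2(5R^2\Delta)\le\tau\le cn$, then
\[
\omega(W)\lesssim\sqrt D\left(\frac{w_0}{\delta_\tau}+\frac s{\sqrt\tau}\right).
\]
\end{theorem}
\begin{proof}
Let
\[
N=\left\lfloor\frac{n^k}{e(4k)^k\tau^{k-1}}\right\rfloor .
\]
For small $c$ we have $N\ge e\tau$, and $n$ is large enough for Lemma \ref{kernel}. For $1\le j\le2\tau$, the choice of $N$ gives
\begin{equation}\label{terms}
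\binom Nj\mu_{kj}\le\Bigl(\frac{eN}j\Bigr)^j\Bigl(\frac{2kj}n\Bigr)^{kj}\le2^{-j}\Bigl(\frac j{2\tau}\Bigr)^{(k-1)j}.
\end{equation}
Take $\rho$ from Theorem \ref{cube}, and put $\beta=\rho\sqrt{2N/\pi}$. Then $\beta\gtrsim\delta_\tau\ge\sqrt\tau$.

Let $g_1,\ldots,g_N$ be independent Kostlan forms, and let $\chi_i(x)=-\sgn g_i(x)$, with $\sgn0=1$. For unit vectors $x,y$ write $u=\ip xy^{2k}$. Then
\[
\kappa(x,y):=\E\chi_i(x)\chi_i(y)=\frac2\pi\arcsin u\in[0,u].
\]
For $\varepsilon\in\{\pm1\}^N$ define
\[
g_\varepsilon=\frac1{\sqrt N}\sum_i\varepsilon_ig_i,\qquad
L_\varepsilon(x)=\sum_{|U|\le2\tau}\rho^{|U|}\varepsilon_U\chi_U(x),
\]
where $\chi_U=\prod_{i\in U}\chi_i$. Each $g_\varepsilon$ is a Kostlan form.

\emph{The function $L_\varepsilon$ is almost nonnegative against the family.} Choose a factorization $w+h=\tr(A(h)B)$ as in Lemma \ref{rank}(b), and put $B_U=\int\chi_UB\,d\sigma$. Fix the $g_i$ and make any choice of $h_\varepsilon\in W$. With $F(\varepsilon)=A(h_\varepsilon)$ we have
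\[
\E_\varepsilon\int L_\varepsilon\,(w+h_\varepsilon)\,d\sigma=\sum_{|U|\le2\tau}\tr\bigl(\widehat{T_\rho F}(U)B_U\bigr).
\]
Replace $T_\rho F$ by the matrix $\Phi\Phi^T$ of Theorem \ref{cube}. Its degree is at most $2\tau$, so the sum becomes
\[
\int\tr\bigl(\Phi(\chi(x))\Phi(\chi(x))^TB(x)\bigr)\,d\sigma\ge0 .
\]
By the Cauchy--Schwarz inequality, the replacement changes the sum by at most
\[
\zeta=3R2^{-\tau}\Bigl(\sum_{|U|\le2\tau}\|B_U\|_F^2\Bigr)^{1/2}.
\]
This number does not depend on the choice of $h_\varepsilon$. Since $B$ does not depend on the $g_i$, inequality \eqref{terms} gives
\[
\E\sum_{|U|\le2\tau}\|B_U\|_F^2=\sum_{j\le2\tau}\binom Nj\iint\kappa^j\tr(B(x)B(y))\,d\sigma\,d\sigma\le2R^2\Delta^2 .
\]
Therefore $\E\zeta\le1$.

\emph{The linear term.} Write $L_\varepsilon=1-\beta g_\varepsilon+H_\varepsilon$, and let $\Pi$ be the orthogonal projection onto $P$. We have $\E_\varepsilon L_\varepsilon=1$ and $\int h_\varepsilon\,d\sigma\le s$. The previous step thus gives
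\[
\beta\,\E_\varepsilon\ip{g_\varepsilon}{h_\varepsilon}\le w_0+\zeta+s+s\,\E_\varepsilon\|\Pi H_\varepsilon\|_2 .
\]
Take the supremum over the choices of $h_\varepsilon$, and then the expectation over the $g_i$:
\begin{equation}\label{linear}
\beta\,\E\sup_{h\in W}\ip gh\le2w_0+s+s\,\E\|\Pi H_\varepsilon\|_2 .
\end{equation}

\emph{The remaining terms.} Since $\E\chi_i(x)g_i(y)=-\sqrt{2/\pi}\,u$, we have
\[
\E H_\varepsilon(x)H_\varepsilon(y)=\rho^2N\Bigl(\kappa-\frac2\pi u\Bigr)+\sum_{j=2}^{2\tau}\rho^{2j}\binom Nj\kappa^j .
\]
The functions $\kappa-2u/\pi$ and $\kappa^j$ are power series in $u$ with nonnegative coefficients of sum at most $1$. They start at $u^3$ and $u^j$ respectively. Integrating against $Z$ and using Lemma \ref{kernel}, we get
\[
\frac{\E\|\Pi H_\varepsilon\|_2^2}{\rho^2N}\le\vartheta(3k)+\frac1N\sum_{j=2}^{2\tau}\binom Nj\vartheta(kj).
\]
Now $\vartheta(kj)\lesssim j^kn^k\mu_{kj}$ and $n^k/N\lesssim\tau^{k-1}$. By \eqref{terms}, the right side is at most a constant times
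\[
n^{-2k}+\tau^{k-1}\sum_{j\ge2}j^k2^{-j}\Bigl(\frac j{2\tau}\Bigr)^{2(k-1)}\lesssim\tau^{-(k-1)}\le\frac1\tau .
\]
Hence $\E\|\Pi H_\varepsilon\|_2\lesssim\beta/\sqrt\tau$. Substitute this into \eqref{linear}, divide by $\beta$, and apply \eqref{compare}.
\end{proof}

\section{Removing the Denominator}
Theorem \ref{width} does not apply to $\cA(m,K)$ directly, because the denominator varies with the form. We shall average each denominator along a short segment, so that it is bounded above and below, and then divide by it. The direction of the segment must avoid the places where a given form $f_0$ is large. The next lemma provides such directions.

Let $f_0\in C$ with $\int f_0\,d\sigma\le1$, and put $F=f_0+r^{2k}$. Let $z$ be a centered Gaussian vector in $\R^n$ with covariance $I/n$. Define
\[
\varphi(x,v)=\max_{|a|,|b|,|t|\le1}\E F(ax+bv+tz),\qquad\varphi(v)=\varphi(0,v)=\varphi(v,0).
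\]
These functions are continuous. Directly from the definition,
\begin{equation}\label{phi}
f_0(v)+|v|^{2k}\le\varphi(v),\qquad\varphi(0)\lesssim1,\qquad\varphi(x+tv)\le\varphi(x,v)\ \text{ for }|t|\le1 .
\end{equation}

\begin{lemma}\label{directions}
There are constants $c_1,c_2$ such that:
\begin{enumerate}
\item[(a)] $\int\varphi(x,v)\,d\sigma(x)\le c_1\varphi(v)$ for every $v\in\R^n$.
\item[(b)] For every $m$ there is a set $\mathcal Y\subset\{\varphi\le c_2\}$ of at most $D_{2m}$ points such that, for all $q\in P_{n,2m}$ and $\Theta\ge1$,
\[
|q(v)|\le D_{2m}(2\Theta)^{2m}\max_{y\in\mathcal Y}|q(y)|\qquad\text{whenever }\varphi(v)\le\Theta .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $z'$ be an independent copy of $z$. The event $|z'|\ge1/2$ has probability at least $1/2$ and is independent of $z'/|z'|$. On this event, homogeneity gives $\varphi(z'/|z'|,v)\le4^k\varphi(z',v)$. It is therefore enough to bound $\E\varphi(z',v)$.

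For fixed $z'$, the function $\E_zF(az'+bv+tz)$ is a nonnegative polynomial of degree at most $2k$ in $(a,b,t)$. Its maximum on $[-1,1]^3$ is thus at most a constant times its average there. Finally,
\[
\E F(az'+bv+tz)=\E F\bigl(bv+\sqrt{a^2+t^2}\,z\bigr)\le2^k\varphi(v).
\]

(b) Let $\varphi(v)\le\Theta$. By (a) there is a unit vector $x$ with $\varphi(x,v)\le3c_1\Theta$ and $\varphi(x)\le3c_1\varphi(0)$. For $|a|,|t|\le1$, the polynomial $b\mapsto\E F(ax+bv+tz)$ is bounded by $3c_1\Theta$ on $[-1,1]$ and by $\varphi(x)$ at $b=0$. By Markov's inequality its derivative is at most $12k^2c_1\Theta$ in absolute value on $[-1,1]$. Hence $\varphi(x+bv)\le c_2$ for $|b|\le1/\Theta$.

The coefficient of $b^{2m}$ in $q(x+bv)$ is $q(v)$. Chebyshev's bound on leading coefficients gives
\[
|q(v)|\le(2\Theta)^{2m}\max_{\varphi\le c_2}|q| .
\]
The set $\{\varphi\le c_2\}$ is compact. Choose $\mathcal Y$ in it to maximize the absolute interpolation determinant for the restrictions of $P_{n,2m}$. The Lagrange basis is then bounded by $1$ on this set, so $\max_{\varphi\le c_2}|q|\le D_{2m}\max_{\mathcal Y}|q|$.
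\end{proof}

\begin{theorem}\label{remove}
There is $\eta_0>0$ with the following property. Let $K\subseteq C_{n,2m+2k}$ be a spectrahedral shadow of size $R$, and let $f_0$ be as above. Let $\theta>0$, $\nu\ge k$ and $0<\eta\le\eta_0$. Then the set
\[
\bigl\{h\in P\mid f_0+h\in\cA(m,K),\ \|h\|_{(\nu)}\le\theta\bigr\}
\]
is a union of at most $D_{2m}$ subsets $W$, for each of which there is a Borel function $w'$ on $\sph$ satisfying
\[
\int w'\,d\sigma\lesssim1+\eta\theta,\qquad0\le w'\lesssim n^k+\theta,
\]
such that the family $w'+h$, $h\in W$, has rank at most $(RD_\nu D_j)^{O(1)}$. Here $j$ is a positive integer with
\[
j\lesssim\frac1\eta\Bigl(\log D_{2m}+(m+1)\log\frac{2+\theta}\eta\Bigr).
\]
\end{theorem}
\begin{proof}
Put $\Theta=\theta+\varphi(0)+1$, and
\[
b=D_mD_{2m}(2\Theta)^{2m}(12/\eta^2)^m,\qquad d=\Bigl\lceil\frac4\eta\log\frac{8b}{\eta^2}\Bigr\rceil,\qquad j=2k(d+1).
\]
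Call a family \emph{small} if its rank is at most $(RD_\nu D_j)^{O(1)}$. A bounded number of sums and products of small families is small. Note that $j\ge m$ and $D_j\ge d+2$.

For each $h$ choose a nonzero $q_h\in Sq_{n,2m}$ with $q_h(f_0+h)\in K$. Sort the $h$ according to a point $y\in\mathcal Y$ at which $q_h$ is largest, and let $W$ be one of the resulting classes. The set $\{\varphi\le\Theta\}$ has interior points, so $q_h(y)>0$ by Lemma \ref{directions}(b). We normalize $q_h(y)=(12/\eta^2)^m$.

Put $w(x)=\varphi(x,y)$. We have $|y|\lesssim1$ by \eqref{phi}, $\int w\,d\sigma\le c_1c_2$ by Lemma \ref{directions}(a), and $w\lesssim n^k$ by \eqref{sup}. Where $w(x)>\theta$, the family $w+h=(w-\theta)+(\theta+h)$ is already small. It remains to work on
\[
X=\{x\in\sph\mid w(x)\le\theta\}.
\]

\emph{Step 1: bounding the denominator.} Let $Q_h(x)$ be the average of $q_h(x+ty)$ over $|t|\le\eta$.

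For $p\in P_{n,m}$, the coefficient of $t^m$ in $p(x+ty)$ is $p(y)$. Among monic polynomials of degree $m$, the Legendre polynomial has the least mean square on $[-1,1]$, namely $4^m\binom{2m}m^{-2}/(2m+1)\ge12^{-m}$. So the average of $p(x+ty)^2$ minus $(\eta^2/12)^mp(y)^2$ is a positive semidefinite quadratic form in $p$. Pairing it with a Gram matrix of $q_h$ shows that $Q_h-1$ has rank at most $D_m$.

For $x\in X$, inequality \eqref{phi} gives $\varphi(x+ty)\le\Theta$. Hence $Q_h\le b/D_m$ on $X$ by Lemma \ref{directions}(b). Since $Q_h$ has rank at most $D_m$, Lemma \ref{rank}(c) applies. Thus on $X$,
\begin{equation}\label{step1}
Q_h,\quad Q_h-1,\quad b-Q_h\quad\text{are small.}
\end{equation}

\emph{Step 2: averaging the certificate.} Fix $2k+1$ distinct nodes $t_i\in[-1,1]$, and put $v_i=x+t_iy$. Lagrange interpolation gives
\[
h(x+ty)-h(x)=\sum_i\gamma_i(t)h(v_i),\qquad\sum_i|\gamma_i(t)|\,|v_i|^{2k}\le c_3\eta\quad(|t|\le\eta),
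\]
with $\gamma_i$ independent of $h$. Therefore $c_3\eta\theta+h(x)-h(x+ty)$ equals
\[
\theta\Bigl(c_3\eta-\sum_i|\gamma_i||v_i|^{2k}\Bigr)+\sum_i|\gamma_i|\bigl(\theta|v_i|^{2k}-\sgn(\gamma_i)h(v_i)\bigr),
\]
which is a small family of functions of $(x,t)$. Put
\[
U_h=(w+h+c_3\eta\theta)/\theta .
\]
With $v=x+ty$, the function $\theta Q_hU_h$ is the average over $t$ of
\[
q_h(v)(f_0+h)(v)+q_h(v)\bigl(w(x)-f_0(v)\bigr)+q_h(v)\bigl(c_3\eta\theta+h(x)-h(v)\bigr).
\]
The first term is small by Lemma \ref{rank}(a). The second is small because $f_0(v)\le w(x)$. The third is a product of small families. Hence
\begin{equation}\label{step2}
Q_hU_h\quad\text{is small.}
\end{equation}

\emph{Step 3: polynomials in $U_h$.} Let $\eta_0\le\min(1,1/c_3)$. On $X$, the functions $1+U_h$ and $3-U_h$ are $(\theta+h)/\theta$ and $(\theta-h)/\theta$, each increased by a nonnegative function of $x$. So both are small.

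Every polynomial in $U_h$ of degree at most $d+1$ lies in the span of the functions $w^ip$ with $i\le d+1$ and $p\in P_{n,j}$. Hence sums of squares of such polynomials are small.

By the Markov--Luk\'acs theorem \cite[Section 1.21]{Sz}, a polynomial $E(t)$ of degree at most $2d+2$ that is nonnegative on $[-1,3]$ has the form $\sigma_0+(1+t)(3-t)\sigma_1$. Here $\sigma_0$ and $\sigma_1$ are sums of squares of degree at most $2d+2$. Thus $E(U_h)$ is small on $X$ for every such $E$.

\emph{Step 4: division.} Put
\[
p(t)=\Bigl(\frac{3-t}{3+\eta}\Bigr)^d,\qquad\zeta=\frac{\eta^2}{2b}.
\]
We have $p\ge1$ on $[-1,-\eta]$. On $[-\eta/2,3]$ we have $p^2\le e^{-\eta d/4}\le\zeta/4$. So the polynomials
\[
E_1=\zeta-(t+\eta/2)p^2,\qquad E_2=t+\eta+p^2
\]
are nonnegative on $[-1,3]$. Evaluate $p,E_1,E_2$ at $U_h$. Expanding shows that
\[
U_h+2\eta=E_2+\frac2\eta\Bigl(Q_hE_1+p^2Q_hU_h+\frac\eta2p^2(Q_h-1)+\zeta(b-Q_h)\Bigr).
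\]
By \eqref{step1}, \eqref{step2} and Step 3, the right side is small on $X$. The theorem follows with $w'=w+(c_3+2)\eta\theta$.
\end{proof}

\section{Volume of the Forms with a Certificate}
\begin{theorem}\label{main}
Let $0\le m\le n$, and let $K\subseteq C_{n,2m+2k}$ be a spectrahedral shadow of size $R$. Put $\ell=\log(nR)+m\log(en/m)$, where the second term is zero for $m=0$. If $\ell\le n$, then
\[
\varrho(\cA(m,K))\lesssim\Bigl(\frac\ell n\Bigr)^{(k-1)/2}\log^\gamma\frac{en}\ell,\qquad\gamma=\frac{k^2+4k-3}4 .
\]
\end{theorem}
\begin{proof}
We may assume that $\ell/n$ is below a small constant, since otherwise the claim is trivial. In particular $n$ is large. Put
\[
\Lambda=\log\frac{en}\ell,\qquad\eta=\eta_0\Lambda^{-(k+3)/2},\qquad\nu=\lceil\ell/\eta\rceil,\qquad\tau=\lceil c_4\ell\Lambda/\eta\rceil,
\]
where $c_4$ is a large constant. The smallness of $\ell/n$ ensures $k\le\nu\le\tau\le cn$. We have $m\le\ell$, and so $(m+1)\Lambda\lesssim\ell$. Also $\log D_{2m}\lesssim\ell$. Write $\delta=\delta_\tau$. Then
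\begin{equation}\label{param}
\frac{\eta\theta_\nu}\delta\le\eta\Lambda\Bigl(\frac\tau\nu\Bigr)^{(k-1)/2}\lesssim\frac1\Lambda,\qquad\frac1{\sqrt\tau}\lesssim\frac1\Lambda,\qquad\frac\delta{\sqrt n}\le e^{k\Lambda}.
\end{equation}

Let $\mathcal B$ be the unit ball of the norm
\[
\|h\|_*=\max\bigl(\|h\|_2,\ \|h\|_\infty/\sqrt n,\ \|h\|_{(\nu)}/\theta_\nu\bigr).
\]
By Lemma \ref{random} and \eqref{compare}, $\E\|G\|_*\lesssim\sqrt D$.

Let $\widehat S$ and $\widehat C$ be the parts of $\cA(m,K)$ and $C$ where $\int f\,d\sigma\le1$. With $\varrho=\varrho(\cA(m,K))$ we have $\vol\widehat S=\varrho^{D-1}\vol\widehat C$. Define
\[
V(s)=\sup_{f\in P}\vol\bigl(\widehat S\cap(f+s\mathcal B)\bigr).
\]

\emph{The initial scale.} Let $s_1=n^{-1/2}$. The integral of $\vol(\widehat S\cap(f+s_1\mathcal B))$ over $f\in P$ equals $\vol\widehat S\cdot\vol(s_1\mathcal B)$. The integrand vanishes outside $\widehat C+s_1\mathcal B\subseteq3\widehat C-r^{2k}$. Therefore
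\begin{equation}\label{start}
V(s_1)\ge3^{-D}\varrho^{D-1}\vol(s_1\mathcal B).
\end{equation}

\emph{Halving the scale.} We claim that for $s\le s_1$,
\begin{equation}\label{halve}
V(s)\le e^{O(\xi D)}\,V(s/2),\qquad\xi=\frac1{\delta s}+\frac1\Lambda .
\end{equation}
A nonempty set $\widehat S\cap(f+s\mathcal B)$ is contained in $\widehat S\cap(f_0+2s\mathcal B)$ for any of its points $f_0$. Apply Theorem \ref{remove} to $f_0$ with $\theta=2s\theta_\nu$. We have $\log((2+\theta)/\eta)\lesssim\Lambda$, and so $j\lesssim\ell/\eta$. Consequently the ranks given by that theorem have logarithm $O(\ell\Lambda/\eta)$. The values $w'+h$ are $O(n^k)$, and $\log n\le\ell$. So for large $c_4$ the number $\tau$ is admissible in Theorem \ref{width}.

Thus $(\widehat S-f_0)\cap2s\mathcal B$ is a union of at most $D_{2m}$ sets $W$. By Theorem \ref{width} and \eqref{param}, each satisfies
\[
\omega(W)\lesssim\sqrt D\Bigl(\frac{1+\eta s\theta_\nu}\delta+\frac s{\sqrt\tau}\Bigr)\lesssim\xi s\sqrt D .
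\]
Sudakov's inequality covers $W$ by $e^{O(\xi D)}$ Euclidean balls of radius $s\sqrt\xi$. The dual inequality covers each of these by $e^{O(\xi D)}$ translates of $(s/2)\mathcal B$. Finally, $\log D_{2m}\lesssim\ell\le n/\Lambda\le\xi D$. This proves \eqref{halve}.

\emph{Conclusion.} Starting from $s_1$, halve $s$ until it first reaches a value $s_0\le1/\delta$. By \eqref{param} there are $O(\Lambda)$ steps. The terms $1/(\delta s)$ form a geometric series with sum at most $2$. Hence the values of $\xi$ have bounded sum, and
\[
V(s_1)\le e^{O(D)}V(s_0)\le e^{O(D)}\vol(s_0\mathcal B).
\]
Comparing with \eqref{start} and using $s_0\le s_1$, we obtain
\[
\varrho\lesssim\frac{s_0}{s_1}\le\frac{\sqrt n}\delta\le\Bigl(\frac\tau n\Bigr)^{(k-1)/2}\sqrt\Lambda .
\]
Since $\tau\lesssim\ell\Lambda^{(k+5)/2}$, this is the stated bound.
\end{proof}

\begin{theorem}\label{artin}
For $1\le m\le n$,
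\[
\frac{(m/n)^{(k-1)/2}}{\sqrt{\log(en/m)}}\ \lesssim\ \varrho(\cU(m))\ \le\ \varrho(\cA(m))\ \lesssim\ \Bigl(\frac mn\Bigr)^{(k-1)/2}\log^{k^2}\frac{en}{m}.
\]
\end{theorem}
\begin{proof}
The lower bound is Proposition \ref{lower}. For the upper bound take $K=Sq_{n,2m+2k}$, so that $m\le\ell\lesssim m\log(en/m)$. If $\ell\le n$, apply Theorem \ref{main} and note that $\gamma+(k-1)/2\le k^2$. If $\ell>n$, the right side is bounded below by a positive constant and the claim is trivial.
\end{proof}

\begin{cor}\label{almostall}
There is $c>0$ such that $\vol\overline{\cA(m)}\le2^{-(D-1)}\vol\overline C$ whenever $1\le m\le cn$.
\end{cor}
\begin{proof}
The upper bound in Theorem \ref{artin} depends only on $m/n$, and it tends to zero with $m/n$.
\end{proof}

\begin{cor}\label{shadows}
Let $n^{k+1}\le R\le e^n$ and $t=(\log R)/n$. Let $\varrho_R$ be the supremum of $\varrho(K)$ over all spectrahedral shadows $K\subseteq C$ of size at most $R$. Then
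\[
t^{(k-1)/2}\log^{-k/2}(e/t)\ \lesssim\ \varrho_R\ \lesssim\ t^{(k-1)/2}\log^\gamma(e/t).
\]
\end{cor}
\begin{proof}
The upper bound is Theorem \ref{main} with $m=0$, and it is trivial if $\log(nR)>n$. The cone $\cU(m)$ is a spectrahedral shadow of size $D_{m+k}$. Let $m\le n$ be the largest integer with $D_{m+k}\le R$. Then $m\ge1$ and $m/n\gtrsim t/\log(e/t)$, so the lower bound follows from Proposition \ref{lower}.
\end{proof}

\end{document}
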